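\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\BA}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\fw}{\mathfrak{w}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
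\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\WO}{\mathrm{WO}}
\newcommand{\WF}{\mathrm{WF}}
\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}
\newcommand{\bs}{\backslash}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title[Automorphic descents for reductive groups]{On automorphic descents for arbitrary reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The automorphic descent of Ginzburg, Rallis and Soudry, and its later variants, rest on calculations made for one family of groups and nilpotent orbits at a time. In this paper we develop the method for every reductive group and every nilpotent orbit, under a single condition on a Slodowy slice. Globally, we determine the constant terms of the descent and give criteria for it to be cuspidal, nonzero and generic. Over a $p$-adic field, we prove that descent preserves unitarity and finite length, and takes tempered representations to sums of discrete series. We also show that it takes Satake parameters of Arthur type to parameters of the same kind, when the Arthur $\SL_2$ is principal in a Levi subgroup whose center contains the rest of the parameter. As an application we obtain two functorial descents from residual representations of $E_7$ to $G_2$, one of which is that of Hundley and Liu.
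\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected reductive group over a field $K$, which is either a number field $F$ with adele ring $\BA$, or a $p$-adic field $k$. Fix a non-trivial character $\psi$ of $F\bs\BA$ or of $k$, and a non-degenerate invariant symmetric form $\la\ ,\ \ra$ on the Lie algebra $\fg$. Let $(e,h,f)$ be an $\mathfrak{sl}_2$-triple in $\fg$. Denote by $H$ its centralizer in $G$, by $H^0$ the identity component of $H$, and by $\fh$ the Lie algebra of $H$.

The Fourier coefficients attached to $f$ turn automorphic forms on $G$ into automorphic functions on $H$ or on a double cover of $H$. Ginzburg, Rallis and Soudry applied this operation to certain residual representations, and so inverted the functorial transfer from classical groups to general linear groups (\cite{GRS11}). The method has since been carried to general spin groups (\cite{HS16}), to twisted descents (\cite{JZ20}) and to $G_2$ (\cite{HL23}). Each time one has to compute constant terms, prove non-vanishing and find the unramified components, by calculations special to the case at hand. In \cite{JL14}, Jiang and Liu made such calculations for three further families of residual representations of $\Sp_{2n}$, with a more general theory of descents as the stated goal.

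We begin with the definition of the descent and with the hypothesis under which we study it. The theorems are stated in Section 2.

\subsection{Fourier coefficients and descents}
If $K=F$, let $\pi$ be an automorphic representation of $G(\BA)$, realized on smooth functions. If $K=k$, let $\pi$ be a smooth representation of $G(k)$. Let $U=\exp\fu$ be a unipotent subgroup, and let $x\in\fg$ be orthogonal to $[\fu,\fu]$. Then $\psi_x(\exp X)=\psi(\la x,X\ra)$ is a character of $U$. Globally, we put $[U]=U(F)\bs U(\BA)$ and write $\pi(\fu,x)$ for the space of functions
$$
\varphi_{\fu,x}(g)=\int_{[U]}\varphi(ug)\psi_x(u)^{-1}\,du,\qquad \varphi\in\pi .
$$
Locally, $\pi(\fu,x)$ is the twisted Jacquet module of $\pi$ for $(U,\psi_x)$.

Let $\fg=\bigoplus\fg_i$ be the grading by $h$, and put $N=\exp\fg_{\geq1}$ and $V=\exp\fg_{\geq2}$. As in \cite{GGS21}, $\WO(\pi)$ is the set of nilpotent $f\in\fg(K)$ with $\pi(\fg_{\geq2},f)\neq0$.

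The form $\la f,[\ ,\ ]\ra$ makes $\fg_1$ a symplectic space. It defines a double cover $\wt H$ and a Weil representation $\omega$ of $\wt H\ltimes N$, in which $V$ acts by $\psi_f$. The \emph{descent} $\cD(\pi)$ is, globally, the span of the functions
\begin{equation}\label{descent}
\cD(\varphi,\Phi)(g)=\int_{[N]}\varphi(ng)\ol{\theta_\Phi(ng)}\,dn,\qquad g\in\wt H(\BA),
\end{equation}
where $\varphi\in\pi$ and $\theta_\Phi$ is the theta series of $\Phi\in\omega$. Locally it is the space of coinvariants $(\pi\otimes\ol\omega)_N$. In both cases $\cD(\pi)\neq0$ if and only if $f\in\WO(\pi)$. If $f$ is even, then $\omega=\psi_f$ and no cover is needed.

\subsection{First occurrence}
Let $\cS=f+\fg^e$ be the Slodowy slice. One has $\fg^e=\fh\oplus\fg^e_{>0}$, and we denote by $\mu:\cS\rightarrow\fh$ the projection to the first summand.

\begin{defn}\label{first}
Let $\Omega$ be a set of nilpotent elements. We call $f$ a \emph{first occurrence} for $\Omega$ if $\Omega$ contains no element $f+z$ with $0\neq z\in\fg^e_{>0}$. If $\Omega$ is a closed $G$-stable subvariety of the nilpotent cone and this holds over $\ol K$, we call $f$ a \emph{geometric first occurrence} for $\Omega$.
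\end{defn}

For example, let $G=\Sp_{2n}$ and let $f$ have partition $[(2\ell)1^{2n-2\ell}]$. Then \eqref{descent} is the Fourier--Jacobi descent of \cite{GRS11}. In this case $f$ is a geometric first occurrence as soon as no partition in $\Omega$ has a part $\geq2\ell+2$ (see the end of Section 3).

For $\pi$ in a global Arthur packet, Jiang's conjecture \cite{J14} bounds $\WO(\pi)$ by the closure of the Barbasch--Vogan dual orbit. For that closure, Definition \ref{first} is a condition on the Arthur $\SL_2$ alone. It holds in particular when $\mu$ embeds $\Omega\cap\cS$ in $\fh$. Collapsing slices of this kind are studied in \cite{AEM} in connection with $W$-algebras.

\subsection{The objective of this paper}
We show that Definition \ref{first} is enough for the descent method to work, and that the proofs can be given once for all $G$ and $f$.

The global argument uses the deformation of gradings and the quasi-Whittaker coefficients of Gomez, Gourevitch and Sahi (\cite{GGS17}, \cite{GGS21}, see also \cite{GGKPS}). They treat maximal orbits, where all of $\WO(\pi)\cap\cS$ reduces to $f$. For a descent one must allow arbitrary Fourier coefficients in the directions of $\fh$. The new point is Lemma \ref{basic}, which shows that these directions never interfere. A composition law for generalized Whittaker models of classical groups over local fields is proved in \cite{JLLMZ}.

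The local argument uses the compact subgroups of M{\oe}glin and Waldspurger (\cite{MW87}, \cite{V14}), and stable integrals of the kind considered in \cite{LM15}. The unitarity statement is an analogue of Bernstein's theorem on highest derivatives for $\GL_n$ (\cite{B84}). For classical groups and generic $L$-parameters, the discreteness of first descents is due to Jiang and Zhang (\cite{JZ18}, see also \cite{CJLZ}). They use the local Langlands correspondence and the local Gan--Gross--Prasad conjecture, and obtain finer information. Our proof uses no classification.

The Satake parameters are found from the geometry of a resolution of $\Omega\cap\cS$. That argument is close in spirit to Fu's description of the symplectic resolutions of nilpotent orbits (\cite{F03}).

Some limits should be stated. Our non-vanishing criterion takes a maximal Fourier coefficient of $\pi$ as input, so it does not settle the existence part of Jiang's conjecture. We do not prove that descents are irreducible, and we do not treat archimedean local fields.

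Section 3 contains the basic lemma. The four theorems of Section 2 are proved in Sections 4 to 7, in order.

\section{The Main Results}

If a group acts on a vector space $W$, we write $|W|$ for the absolute value of the determinant of the action.

Let $\lambda$ be a $K$-rational cocharacter of $H$. It defines a parabolic subgroup $LR$ of $G$, where $L$ is the centralizer of $\lambda$ and $\fr$ is the sum of the positive weight spaces. Put $L_H=L\cap H$, $R_H=R\cap H$ and $N_L=L\cap N$. We denote by $r_\lambda$ the normalized constant term, or the normalized Jacquet module, along $R$ for $G$ and along $R_H$ for $H$. Thus the unnormalized one is divided by $|\fr|^{1/2}$ or by $|\fr_H|^{1/2}$.

The triple $(e,h,f)$ lies in $\fl$. The coinvariants of $\omega$ under $\exp\fr_1$ have the form $|\fr_1|^{1/2}\omega_L$, where $\omega_L$ is the Weil representation for $L$ twisted by a Weil index. Let $\cD^L$ be the descent for $L$ formed with $\omega_L$. Finally, define a character of $L_H$ by
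$$
\kappa_\lambda=|\fr^f/\fr_H|^{1/2},\qquad \fr^f=\fr\cap\fg^f .
$$

\subsection{Global descents}
An element of $\WO(\pi)$ is called \emph{maximal} if its geometric orbit is maximal among those meeting $\WO(\pi)$.

\begin{thm}\label{main1}
Let $\pi$ be an automorphic representation of $G(\BA)$, and assume that $f$ is a first occurrence for $\WO(\pi)$. Then the following hold.
\begin{enumerate}
\item For every $\lambda$, the two spaces
$$
r_\lambda(\cD(\pi))\quad\text{and}\quad\kappa_\lambda\cdot\cD^L(r_\lambda\pi)
$$
have the same closure for locally uniform convergence.
\item $\cD(\pi)$ is cuspidal if and only if $f\notin\WO(r_\lambda\pi)$ for every $\lambda$ that is not central in $H^0$.
\item Every $y\in\WO(\cD(\pi))$ has the form $\mu(x)$ with $x\in\WO(\pi)\cap\cS$.
\item Assume that $f$ is a geometric first occurrence for some $\Omega\supset\WO(\pi)$. If $x\in\cS$ is a maximal element of $\WO(\pi)$, then $\mu(x)\in\WO(\cD(\pi))$. In particular $\cD(\pi)$ is nonzero, and it is generic if $\mu(x)$ is regular in $\fh$.
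\end{enumerate}
\end{thm}

For the Fourier--Jacobi descents of $\Sp_{2n}$, the $H^0$-module $\fg^f/\fh$ is the standard representation plus trivial ones. Hence $\kappa_\lambda=|\det|^{1/2}$ on the general linear factors of $L_H$. This is the passage from the exponent $-\frac{b+1}{2}$ to $-\frac b2$ found in \cite[Sections 5--7]{JL14}.

\subsection{Local descents}
Let $\pi$ be a smooth representation of $G(k)$ of finite length. By \cite{HC99}, its character has an expansion $\sum c_\cO\widehat{m}_\cO$ near the identity, where $m_\cO$ is the invariant measure on the nilpotent orbit $\cO\subset\fg(k)$. Let $\WF(\pi)$ be the closure in $\fg(k)$ of the union of the orbits with $c_\cO\neq0$. It contains $\WO(\pi)$ (\cite{MW87}, \cite{V14}).

\begin{thm}\label{main2}
For such a representation $\pi$, the following hold.
\begin{enumerate}
\item If $\pi$ is unitarizable, so is $\cD(\pi)$. Here $f$ is arbitrary.
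\item If $f$ is a first occurrence for $\WF(\pi)$, then $\cD(\pi)$ is admissible, and $r_\lambda(\cD(\pi))\cong\kappa_\lambda\otimes\cD^L(r_\lambda\pi)$ for every $\lambda$.
\item If $f$ is a geometric first occurrence for some $\Omega\supset\WF(\pi)$, then $\cD(\pi)$ has finite length.
\item Let $\pi$ be irreducible and tempered, and let $f$ be a first occurrence for $\WF(\pi)$ with a nonzero component in each $k$-simple factor of $\fg$. Then $\cD(\pi)$ is a direct sum, with finite multiplicities, of discrete series representations of the cover of $H^0(k)$.
\end{enumerate}
\end{thm}

\subsection{Arthur parameters}
For a parabolic subgroup $P$, write $\fn_P$ for the nilradical and $\fm_P$ for a Levi subalgebra. Let $P_0$ be a parabolic $k$-subgroup of $G$ with Levi subgroup $M_0$. Let $\Omega=\Ad(G)\fn_{P_0}$ be the closure of its Richardson orbit, and put
$$
\cF=\{P\text{ conjugate to }P_0:\ f\in\fn_P\}.
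$$
A character $\chi$ of $M_0(k)$ defines by conjugation a character $\chi_P$ of $P(k)$, for each $k$-rational conjugate $P$ of $P_0$.

Let $A$ be a maximal split torus of $H^0$, and take a cocharacter $\lambda$ of $A$ with $L=Z_G(A)$. The cover of $A(k)$ acts on $\omega_L$ by a character $\gamma$ of finite order, which is trivial if $f$ is even.

\begin{thm}\label{main3}
Assume that $f$ is a geometric first occurrence for $\Omega$.
\begin{enumerate}
\item Over $\ol k$, the variety $\cF$ is a finite union of $H^0$-orbits. For each $P\in\cF$, the group $Q=H^0\cap P$ is parabolic in $H^0$.
\item Every exponent of $A$ in $r_\lambda(\cD(\Ind_{P_0}^G\chi))$ has the form
\begin{equation}\label{exponent}
\gamma^{-1}\cdot\chi_P\cdot|\fr\cap\fm_Q|^{-1/2}\cdot|W^+|^{1/2},\qquad A\subset P\in\cF(k).
\end{equation}
Here $W$ is a representation of the Levi subgroup of $Q$ that depends only on $P$, and $W^+$ is its part of positive $\lambda$-weight. The representation $W$ is a sum of standard representations of distinct symplectic factors, and is zero if $f$ is even.
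\end{enumerate}
\end{thm}

Apart from Weil indices, \eqref{exponent} is an exponent of the representation induced from $Q$ by the product of $\chi_P$ and the Weil representation of $W$.

To express this in terms of dual groups, let $G$ and $H^0$ be split over $F$, and let $f$ be even. The inclusion $Q\subset P$ gives a homomorphism
$$
\ell_P:Z(M_0^\vee)\rightarrow Z(M_Q^\vee).
$$
Let $h_0^\vee$ and $h_Q^\vee$ be the neutral elements of principal $\mathfrak{sl}_2$-triples for $M_0^\vee$ and $M_Q^\vee$. Suppose that an irreducible automorphic representation $\pi$ has Satake parameters
$$
z_v\,q_v^{h_0^\vee/2},\qquad z_v\in Z(M_0^\vee),
$$
at almost all $v$. Then $\pi_v$ is a subquotient of some $\Ind_{P_0}^G\chi_v$, so that $\WO(\pi)\subset\WF(\pi_v)\subset\Omega$. Thus the hypothesis of Theorem \ref{main3} implies those of Theorem \ref{main1}. Moreover, at these places every unramified constituent of $\cD(\pi)$ has Satake parameter
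\begin{equation}\label{satake}
\ell_P(z_v)\,q_v^{h_Q^\vee/2}
\end{equation}
for some $P\in\cF(F_v)$. If $\cF$ is connected, this parameter does not depend on $P$.

\subsection{Descents from $E_7$ to $G_2$}
Let $G$ be the split adjoint group of type $E_7$, and let $f$ be regular in a standard Levi subalgebra of type $(A_5)''$. Then $f$ is even and $H$ is the split group $G_2$. We consider two cases, each given by a maximal Levi subgroup $M$ and a nilpotent orbit $\cO^\vee$ for $G^\vee$. Let $h^\vee$ be the neutral element of a triple for $\cO^\vee$, and let $C$ be the centralizer of that triple.

\textbf{Case I:} $M$ has type $A_6$, $\cO^\vee=A_2+3A_1$, and $C=G_2\times\{\pm1\}$.

\textbf{Case II:} $M$ has type $D_5+A_1$, $\cO^\vee=2A_2$, and $C=G_2\times\SL_2$.

\begin{thm}\label{main4}
Let $\pi$ be an irreducible residual representation of $G(\BA)$ obtained from a globally generic cuspidal representation of $M(\BA)$. Assume that $\pi_v$ has Satake parameter $z_vq_v^{h^\vee/2}$ with $z_v\in C$ for almost all $v$. Then $\cD(\pi)$ is a nonzero, cuspidal and generic representation of $G_2(\BA)$. For each of its irreducible summands, the Satake parameter at almost all $v$ is the $G_2$-component of $z_v$.
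\end{thm}

These residues are governed by the pole at $s=1$ of the exterior cube $L$-function of $\GL_7$ in Case I, and of the degree $32$ $L$-function of $\mathrm{GSpin}_{10}\times\GL_2$ in Case II. Case I is the descent of Hundley and Liu (\cite{HL23}). We have not found Case II in the literature.

\section{A basic lemma}

In this section $K$ is local or global. We first recall root exchange (\cite[Section 7.1]{GRS11}), which is a form of the Stone--von Neumann theorem.

Let $\fu=\fc\oplus\fw^-\oplus\fw^+$ be the Lie algebra of a unipotent subgroup, with $[\fu,\fu]\subset\fc$. Suppose that the form $\la x,[\ ,\ ]\ra$ on $\fu$ has radical $\fc$, and that $\fw^\pm$ are isotropic. Then $\pi(\fc+\fw^-,x)$ is nonzero if and only if $\pi(\fc+\fw^+,x)$ is. If moreover $x$ is orthogonal to $\fw^\pm$, the two global coefficients $\varphi^\pm$ satisfy
\begin{equation}\label{exglobal}
\varphi^\pm(g)=\int_{\fw^\pm(\BA)}\varphi^\mp(\exp(w)g)\,dw,
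\end{equation}
and the integrands are Schwartz functions of $w$. Locally,
\begin{equation}\label{exlocal}
\pi(\fc+\fw^-,x)\cong|\fw^+|^{-1}\otimes\pi(\fc+\fw^+,x),
\end{equation}
equivariantly for any group that normalizes $\fc+\fw^\pm$ and fixes their characters.

Let $Z\in\fh$ act diagonalizably on $\fg$ with rational eigenvalues, and let $\fg_{i,j}$ be the joint eigenspaces of $(h,Z)$. For $t\geq0$ we say that $\fg_{i,j}$ has \emph{$t$-weight} $i+tj$. We use the following subspaces.
\begin{itemize}
\item $\fv_t$ is the sum of the $\fg_{i,j}$ of $t$-weight $>1$.
\item $\fw_t^\pm$ is the sum of those of $t$-weight $1$ with $\pm j>0$, and $\fv_t^\pm=\fv_t+\fw_t^\pm$.
\item $\fa_t=\fw_t^+\cap\fg^f$.
\item $\fe$ is the part of $\fg^e$ with $j<0$, and $\fe_t$ is its part of $t$-weight $-1$.
\end{itemize}
The spaces $\fw_t^\pm$ vanish for all but finitely many $t$, and $\fv_{t\pm\epsilon}=\fv_t^\pm$ for small $\epsilon>0$. The form $\la f,[\ ,\ ]\ra$ pairs $\fg_{i,j}$ with $\fg_{2-i,-j}$, and its radical $\fg^f$ lies in $\fg_{\leq0}$. Hence it pairs $\fw_t^-$ perfectly with $\fw_t^+/\fa_t$. Since $\fg^e$ is dual to $\fg^f$, the space $\fe_t$ is dual to $\fa_t$.

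The next three lemmas are variants of arguments in \cite{GGS21}. We prove them in the form that we need.

\begin{lem}\label{step}
Let $z\in\fe$ and $x=f+z$.
\begin{enumerate}
\item If the $t$-weights of $z$ are $\geq-2$, then $\pi(\fv_t,x)\neq0$ if and only if $\pi(\fv_t^-,x)\neq0$.
\item If they are $>-2$, then $\pi(\fv_t^-+\fa_t,x)\neq0$ if and only if $\pi(\fv_t^+,x)\neq0$. Hence $\pi(\fv_t^-,x)\neq0$ if and only if $\pi(\fv_t^+,x+z')\neq0$ for some $z'\in\fe_t$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The components of $x$ have $j\leq0$, so $x$ is orthogonal to $[\fw_t^-,\fw_t^-]$ and defines a character of $\fv_t^-$. Expand $\pi(\fv_t,x)$ along the abelian quotient $\fv_t^-/\fv_t$. It suffices to show that all characters of $\fv_t^-$ extending that of $\fv_t$ are conjugate under $\exp\fw_t^+(K)$. This means that the pairing $\la x,[\ ,\ ]\ra$ between $\fw_t^-$ and $\fw_t^+$ has no kernel in $\fw_t^-$.

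Let $0\neq w\in\fw_t^-$, and let $w_j$ be its nonzero component with $j$ largest. Choose $w'\in\fw_t^+$ of $Z$-weight $-j$ with $\la f,[w_j,w']\ra\neq0$. Comparing $Z$-weights gives $\la x,[w,w']\ra=\la f,[w_j,w']\ra\neq0$.

(2) Now $z$ is orthogonal to all brackets of elements of $t$-weight $\geq1$. The first assertion is root exchange with $\fc=\fv_t+\fa_t$. The second follows by expanding along $\fa_t$.
\end{proof}

In particular, when the weights allow it, non-vanishing of $\pi(\fv_t,x)$ passes to smaller $t$ with the same $x$.

\begin{lem}\label{quasi}
Let $S\in\fg$ act diagonalizably with rational eigenvalues. Let $x$ have $S$-weight $-2$, and let $x'$ have all $S$-weights $>-2$. If $\pi(\fg^S_{>1},x+x')\neq0$, then $x\in\WO(\pi)$.
\end{lem}

\begin{proof}
By the graded Jacobson--Morozov theorem we may take $x=f$ and $S=h+Z$ with $Z\in\fh$. We have $\fg=[f,\fg]\oplus\fg^e$. Conjugating successively by elements of $\exp\fg^S_a$, with $a>0$ increasing, we may assume that $x'\in\fg^e$. Components of $S$-weight $\geq-1$ do not affect the character, and we drop them. Then $x'\in\fe$, and its $t$-weights are $>-2$ for $0\leq t\leq1$. Lemma \ref{step} carries the non-vanishing from $t=1$ down to $t=0$, where $x'$ is orthogonal to $\fv_0=\fg_{\geq2}$.
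\end{proof}

\begin{lem}\label{forward}
Let $0\neq z\in\fe$ have its $t_0$-weights in $(-2,-1]$, and assume that $\pi(\fv_{t_0}^+,f+z)\neq0$. Then there exist $t_1>t_0$ and
$$
\wt z\in z+\sum_{t_0<t<t_1}\fe_t
$$
such that the $t_1$-weights of $\wt z$ are $\geq-2$, the part $z''$ of $t_1$-weight $-2$ is nonzero, and $f+z''\in\WO(\pi)$.
\end{lem}

\begin{proof}
Let $t$ increase from $t_0$. As long as the weights of the current element are $>-2$, Lemma \ref{step}(2) keeps the coefficient nonzero, at the cost of adding an element of $\fe_t$. The added terms have bidegrees different from the earlier ones, so nothing cancels. All weights decrease with $t$, and we stop at the first $t_1$ where one of them equals $-2$. Then $\pi(\fv_{t_1},f+\wt z)\neq0$, and Lemma \ref{quasi} applies with $S=h+t_1Z$.
\end{proof}

\begin{lem}[Basic lemma]\label{basic}
Assume that $f$ is a first occurrence for $\WO(\pi)$. If $z\in\fe_t$ and $z\notin\fh$, then $\pi(\fv_t^+,f+z)=0$.
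\end{lem}

\begin{proof}
Suppose not, and apply Lemma \ref{forward} with $t_0=t$. A vector of $\fe_t\cap\fg_i$ reaches weight $-2$ at time $t(i+2)/(i+1)$. Since $z$ has a component with $i\geq1$, we get $t_1\leq3t/2$. On the other hand, each component of $\wt z$ in $\fh$ belongs to some $\fe_{t'}$ with $t'\geq t$. It reaches weight $-2$ only at time $2t'>t_1$. Hence $0\neq z''\in\fg^e_{>0}$ and $f+z''\in\WO(\pi)$, contrary to the assumption.
\end{proof}

We also record what a geometric first occurrence means for the slice. Let $h(t)$ be the cocharacter defined by $h$, and put $\rho(t)=t^2\Ad(h(t))$. This action fixes $f$, preserves nilpotent orbits, and has weight $i+2$ on $\fg^e_i$.

\begin{lem}\label{finite}
Let $f$ be a geometric first occurrence for $\Omega$. Then $\mu:\Omega\cap\cS\rightarrow\fh$ is finite and takes nilpotent values. If $x\in\Omega\cap\cS$ and $Z\in\fh$ is the neutral element of a triple $(y^+,Z,\mu(x))$, then $[h+Z,x]=-2x$.
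\end{lem}

\begin{proof}
The map $\mu$ is equivariant for a contracting action, and its zero fiber is at most a point. Hence it is finite.

For an orbit $\cO\subset\Omega$, the intersection $\cO\cap\cS$ is a symplectic subvariety of $\cO$, and $\mu$ is the moment map of $H$. Let $p$ be an invariant polynomial on $\fh$, homogeneous of positive degree. The Hamiltonian vector field of $p\circ\mu$ is tangent to the fibers of $\mu$, and therefore vanishes. So $p\circ\mu$ is locally constant on $\cO\cap\cS$, and it is zero by homogeneity.

Finally, the connected group $\{\rho(t)\Ad(Z(t))\}$ preserves the finite fiber over $\mu(x)$. Hence it fixes $x$.
\end{proof}

To verify the hypothesis, one can apply Borel's fixed point theorem to the weighted projective space of $\fg^e_{>0}$. It shows that, for a maximal torus $T_H$ of $H$, it is enough to exclude those $f+z$ with
\begin{equation}\label{test}
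\Ad(T_H)z\subset\rho(\Gm)z,\qquad 0\neq z\in\fg^e_{>0}.
\end{equation}
If $f$ is regular in the centralizer of $T_H$, a $T_H$-fixed $z$ cannot occur, because a Kostant slice contains only one nilpotent element. For $f$ of type $[(2\ell)1^{2n-2\ell}]$ in $\mathfrak{sp}_{2n}$, the remaining $z$ are weight vectors of the standard representation of $H^0$. For them $f+z$ is regular in $\mathfrak{sp}_{2\ell+2}$. This justifies the example in Section 1.2.

\section{Proof of Theorem \ref{main1}}

Let $Z$ be the derivative of $\lambda$. We treat two pairs $(\fs,y)$ together.
\begin{itemize}
\item[(a)] $\fs=\fr_H$ and $y=0$.
\item[(b)] $Z$ is the neutral element of a triple $(y^+,Z,y)$ in $\fh$, and $\fs$ is the part of $\fh$ with $j\geq2$.
\end{itemize}
The space $\cD(\pi)(\fs,y)$ consists of constant terms in case (a), and of the Fourier coefficients attached to $y$ in case (b). Let $\varphi_t^\pm$ be the coefficient of $\varphi$ for $(\fs+\fv_t^\pm,f+y)$. Here $t\geq0$ is arbitrary in case (a), and $0\leq t\leq\frac12$ in case (b). For $t=0$ we use only $\varphi_0^+$. The proof has four steps.

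\subsection{Step (1): unfolding the theta series}
Put $N^+=\exp(\fv_0^+)N_L$, so that $N^+\bs N\cong\fw_0^-$. In the mixed model, $\omega$ is induced from the representation $\omega_L$ of $N^+$. Let $\Phi_w\in\omega_L$ be the value of $\Phi$ at $w\in\fw_0^-(\BA)$. Then $\theta_\Phi$ is a sum over $N^+(F)\bs N(F)$ of theta series $\theta^L$ for $\omega_L$.

Unfold this sum in \eqref{descent}, and move $w$ to the right across the argument in $R_HL_H$. The move contributes the Jacobian $|\fr_1|^{-1}$, while $L_H$ acts on the value at $w=0$ through $|\fr_1|^{1/2}\omega_L$. We obtain
\begin{equation}\label{unfold}
\cD(\varphi,\Phi)_{\fs,y}(l)=|\fr_1|^{-1/2}(l)\int_{\fw_0^-(\BA)}\int_{[N_L]}\varphi_0^+(nl\exp w)\,\ol{\theta^L_{\Phi_w}(nl)}\,dn\,dw .
\end{equation}
We use this for $l$ in the cover of $L_H(\BA)$ in case (a), and for $l=1$ in case (b).

One may take $\Phi_w=\phi(w)\Phi'$, where $\phi$ approximates the delta function at $0$ and $\Phi'\in\omega_L$ is arbitrary. The series $\theta^L_{\Phi'}$ are dense among the functions on $[N_L]$ that transform by $\psi_f$ under $\exp\fl_{\geq2}$. Hence $\cD(\pi)(\fs,y)\neq0$ if and only if some $\varphi_0^+$ is nonzero.

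\subsection{Step (2): the deformation}
Let $t>0$, with $t\leq\frac12$ in case (b). The space $\fa_t\cap\fh$ has $j=1/t$, so it lies in $\fs$. Therefore the Fourier expansion of $\varphi_t^-$ along $\fa_t$ is indexed by $z\in\fe_t\cap\fg_{>0}$. The term of index $z$ has the coefficient for $(\fv_t^-+\fa_t,f+y+z)$ as an inner integral.

In case (b), $y$ is orthogonal to $\fv_t^-+\fa_t$ if $t<\frac12$, and lies in $\fe_t$ if $t=\frac12$. So in both cases Lemmas \ref{step}(2) and \ref{basic} show that all terms with $z\neq0$ vanish. Thus $\varphi_t^-$ is the coefficient for $(\fs+\fv_t^-+\fa_t,f+y)$.

Root exchange now applies, with $\fc=\fs+\fv_t+\fa_t$, $\fw^-=\fw_t^-$ and $\fw^+=\fw_t^+\cap[e,\fg]$. It follows that $\varphi_t^-$ and $\varphi_t^+$ are related by \eqref{exglobal}.

\subsection{Step (3): proof of Parts (1) and (2)}
We are in case (a). The group $L_HN_L$ normalizes the algebras $\fc+\fw^\pm$ of Step (2) and fixes their characters. So \eqref{exglobal} gives
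$$
\varphi_t^-(nl)=|\fw_t^+/\fa_t|^{-1}(l)\int_{\fw_t^-(\BA)}\varphi_t^+(nl\exp w)\,dw,
$$
and a similar formula in the other direction. Since $\pi$ is stable under right translation, the restrictions of the $\varphi_t^-$ to $L_HN_L(\BA)$ span the same closed space as those of the $|\fw_t^+/\fa_t|^{-1}\varphi_t^+$.

For large $t$ we have $\fv_t=\fr+\fl_{\geq2}$. Then $\varphi_t^+$ is the coefficient attached to $f$ of the constant term of $\varphi$ along $R$. Moreover,
$$
\bigoplus_{t>0}\fw_t^+=\fr_{\leq0},\qquad\bigoplus_{t>0}\fa_t=\fr^f .
$$
Together with \eqref{unfold}, this shows that the constant terms of $\cD(\pi)$ along $R_H$ span the same closed space as $\cD^L(r_\lambda\pi)$ multiplied by
$$
|\fr_1|^{-1/2}\cdot|\fr_{\leq0}|^{-1}\,|\fr^f|\cdot|\fr|^{1/2}.
$$
Now $\fr$ is a module over $\mathfrak{sl}_2\times L_H$. Hence $\fr_i\cong\fr_{-i}$ and $\fr^f\cong\fr_0\oplus\fr_1$ as $L_H$-modules. The character above is therefore $|\fr^f|^{1/2}=|\fr_H|^{1/2}\kappa_\lambda$. This proves Part (1). Part (2) follows, because every parabolic subgroup of $H^0$ is defined by a cocharacter.

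\subsection{Step (4): proof of Parts (3) and (4)}
We are in case (b). Since $\fs\subset\fv_{1/2}^+$, Steps (1) and (2) give
\begin{equation}\label{half}
y\in\WO(\cD(\pi))\quad\Longleftrightarrow\quad\pi(\fv_{1/2}^+,f+y)\neq0 .
\end{equation}

For Part (3) we may assume that $y\neq0$. Apply Lemma \ref{forward} with $t_0=\frac12$ and $z=y$. Then $t_1\leq1$. The eigenvalues of $Z$ are integers, so $\fe_t\cap\fh=0$ for $\frac12<t<1$. Hence $\wt z\in y+\fg^e_{>0}$. If $t_1<1$, then $z''\in\fg^e_{>0}$, which is excluded. So $t_1=1$, and $x=f+z''$ satisfies $\mu(x)=y$.

For Part (4), write $x=f+y+z$ with $y=\mu(x)$. By Lemma \ref{finite}, $y$ is nilpotent and $x$ has weight $-2$ for $S=h+Z$. We claim that $\pi(\fg^S_{>1},x)\neq0$; this is also proved in \cite{GGS21}.

To see it, run the deformation of Section 3 for a triple through $x$, from its neutral element to $S$. If a nonzero $z'$ were ever needed in Lemma \ref{step}(2), then Lemma \ref{forward} would give an element of $\WO(\pi)$ in the Slodowy slice at $x$, different from $x$. Its orbit would be strictly larger than that of $x$, contrary to maximality. This proves the claim.

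Thus $\pi(\fv_1,f+y+z)\neq0$, with $y+z\in\fe$ of $1$-weight $-2$. By Lemma \ref{step}, $\pi(\fv_{1/2}^+,f+y+z)\neq0$. A component of $z$ in $\fg_i$ has $\frac12$-weight $(i-2)/2>-1$, so $z$ is orthogonal to $\fv_{1/2}^+$. Now \eqref{half} gives $y\in\WO(\cD(\pi))$. This completes the proof of Theorem \ref{main1}.

\section{Proof of Theorem \ref{main2}}

The formula for Jacquet modules in Part (2) follows from Steps (1)--(3) of Section 4. One replaces \eqref{unfold} by Frobenius reciprocity and \eqref{exglobal} by \eqref{exlocal}. In Step (2) one uses that a $p$-adic vector group acts trivially on a smooth module whose coinvariants for all non-trivial characters vanish. We now prove the remaining assertions.

Let $\fo$, $\varpi$ and $q$ be the ring of integers, a uniformizer and the residue cardinality of $k$. Rescaling the form, we may assume that $\psi$ has conductor $\fo$. Put $J(\pi)=\pi(\fg_{\geq2},f)$. By the Stone--von Neumann theorem, $J(\pi)\cong\omega\otimes\cD(\pi)$.

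Choose a graded lattice $\Lambda=\bigoplus\Lambda_i$ in $\fg$ with $[\Lambda,\Lambda]\subset\Lambda$ and $\la f,\Lambda\ra\subset\fo$. Put
$$
\Lambda(n)=\bigoplus_i\varpi^{n(1-i)}\Lambda_i=\Ad(h(\varpi^{-n}))\,\varpi^n\Lambda .
$$
Then $[\Lambda(n),\Lambda(n)]\subset\varpi^n\Lambda(n)$ and $\la f,\Lambda(n)\ra\subset\varpi^{-n}\fo$. For $c$ large, and $n$ large in terms of $c$, consider the groups
$$
K_n=\exp(\varpi^c\Lambda(n))\subset K_n'=\exp(\varpi^{-c}\Lambda(n)).
$$
By the Campbell--Hausdorff formula, $\psi_f$ is a character of $K_n$, and $K_n'$ normalizes $(K_n,\psi_f)$. Let $\pi_n\subset\pi$ be the corresponding eigenspace. For $\exp X,\exp Y\in K_n'$, the same formula shows that
\begin{equation}\label{comm}
[\exp Y,\exp X]\ \text{ acts on $\pi_n$ by }\ \psi(\la f,[Y,X]\ra).
\end{equation}

Let $v\in\pi$ be fixed by $\exp(\varpi^c\Lambda_1)$, and let $v_n$ be its projection to $\pi_n$. For large $n$, the sets $\exp(\varpi^c\Lambda(n)_i)$ with $i\leq1$ fix $v$. They generate a closed subgroup on which $\psi_f$ is trivial, and $K_n$ is the product of $K_n\cap V$ with this subgroup. Hence
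\begin{equation}\label{average}
v_n\ \text{ is the average of $v$ over $K_n\cap V$ against }\psi_f^{-1}.
\end{equation}
In particular $v$ and $v_n$ have the same image in $J(\pi)$.

\subsection{Proof of Part (1)}
Let $v,v'\in\pi$. For a compact open subgroup $V'$ of $V$, put
$$
I(V')=\int_{V'}(\pi(u)v,v')\,\psi_f(u)^{-1}\,du .
$$
For $d\geq0$ let $V(n,d)=\exp(\varpi^d\Lambda(n)_{\geq2})$. We claim that
\begin{equation}\label{stable}
I(V')=I(V(n,d))\quad\text{whenever}\quad V(n,d)\subset V'\subset K_n'\cap V,
\end{equation}
provided that $c$ is large in terms of $d,v,v'$, and $n$ is large in terms of $c$.

Let $E$ be the projector for $(V(n,d),\psi_f)$. By \eqref{average}, $Ev=Ev_n$ and $Ev'=Ev_n'$ lie in $\pi_n$. Let $u=\exp X$ lie in $K_n'\cap V$ but not in $V(n,d)$. The form $\la f,[\ ,\ ]\ra$ pairs $\fg_{\geq2}$ perfectly with $\fg_{\leq0}\cap[e,\fg]$. So there is $Y$ in the latter space with
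$$
\la f,[Y,\varpi^d\Lambda(n)_{\geq2}]\ra\subset\fo,\qquad\psi(\la f,[Y,X]\ra)\neq1 .
$$
The pairing matches the degrees $i$ and $2-i$. Hence $Y\in\varpi^{-c}\Lambda(n)_{\leq0}$ once $c-d$ exceeds a constant independent of $n$.

For large $n$ every such $\exp Y$ fixes $v$ and $v'$, and hence also $v_n$ and $v'_n$. By \eqref{comm} it fixes $Ev$ and $Ev'$, and it multiplies $\pi(u)Ev$ by a scalar different from $1$. Therefore $(\pi(u)Ev,Ev')=0$. Since $I(V')$ is unchanged when $v,v'$ are replaced by $Ev,Ev'$, this proves \eqref{stable}.

Let $g\in H(k)N(k)$. For suitable $d$ and $c$, the groups $V(n,0)$, $V(n+1,0)$ and $gV(n,0)g^{-1}$ are all covered by \eqref{stable}. So $I(V(n,0))$ is constant for large $n$. Since $g$ preserves $\psi_f$ and the Haar measure of $V$, the limit is an $H(k)N(k)$-invariant Hermitian form on $\pi$.

For $v=v'$ its value is a positive multiple of the squared norm of the average of $v$ over $V(n,0)$. These groups exhaust $V$. Hence the form is non-negative, and its null space is exactly the kernel of $\pi\rightarrow J(\pi)$. Thus $\omega\otimes\cD(\pi)$ is unitarizable, and so is $\cD(\pi)$.

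\subsection{Proof of Part (2)}
Put $\Delta=\Lambda\cap\fh$, let $\Delta^\perp$ be its dual lattice in $\fh$, and let $H_r=\exp(\varpi^r\Delta)$. For large $r$ we regard $H_r$ as a subgroup of the cover. Fix $c$ so large that some nonzero $\Phi\in\omega$ is fixed by $H_c$ and by $\exp(\varpi^c\Lambda_{\geq1})$.

Fix $b\geq0$. Let $r$ be large and $y\in\varpi^{-r-b}\Delta^\perp$. Then $\psi_y$ is a character of $H_r$. Let $\cD(r,y)\subset\cD(\pi)$ be its eigenspace, and put
$$
\cB_n=f+\varpi^{2n}y+\varpi^{2n}(\varpi^{n+c}\Lambda+\varpi^r\Delta)^\perp .
$$
We first show that
\begin{equation}\label{bound}
\dim\cD(r,y)\leq\liminf_{n\rightarrow\infty}\ \sum_\cO c_\cO\,q^{n\dim\cO}\,m_\cO(\cB_n).
\end{equation}

Take finitely many independent vectors of $\Phi\otimes\cD(r,y)\subset J(\pi)$, and lift them to eigenvectors $v\in\pi$ of the compact group $H_r\exp(\varpi^c\Lambda_{\geq1})$. By \eqref{average}, for large $n$ the vectors $v_n$ are independent and are still eigenvectors of $H_r$. Put $\Lambda'=\varpi^c\Lambda(n)+\varpi^r\Delta$. One has
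$$
[\Lambda',\Lambda']\subset\varpi^r\Lambda',\qquad\la f+y,[\Lambda',\Lambda']\ra\subset\varpi^{2c}\fo+\varpi^{r-b}\fo .
$$
So $\psi_{f+y}$ is a character of $\exp\Lambda'=H_rK_n$, and the $v_n$ transform by it.

The lattice $\Lambda'$ is conjugate into $\varpi^r\Lambda$, where the character expansion is valid. Hence the eigenspace of this character has dimension $\sum c_\cO m_\cO(f+y+\Lambda'^\perp)$. The map $\rho(\varpi^n)$ carries this coset to $\cB_n$, and multiplies $m_\cO$ by $q^{-n\dim\cO}$. This proves \eqref{bound}.

Put $\epsilon=q^{-n}$. Let $x\in\cB_n$, and let $Y'\in\fg^f$ with $\|Y'\|\leq\epsilon$. By the implicit function theorem,
$$
x=\Ad(\exp(Y+Y'))s,\qquad Y\in[e,\fg],\ s\in\cS,\quad\|Y\|,\ \|s-f\|\ll\epsilon .
$$
Then $x=s+[Y,f]+O(\epsilon^2)$. For large $n$ the implied constants do not depend on $r$ or $y$. Since $[Y,f]$ is orthogonal to $\fh$, we get, for $r$ large,
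\begin{equation}\label{slice}
\mu(s)\in\varpi^{2n}(y+\varpi^{-r}\Delta^\perp).
\end{equation}

The map $G\times\cS\rightarrow\fg$ is a submersion. So the invariant Radon measure $m_\cO$ pulls back to $dg\otimes\nu_\cO$, where $\nu_\cO$ is a Radon measure on $\cS$ supported in $\ol\cO\cap\cS$. The homogeneity of $m_\cO$ implies that $\rho(t)$ multiplies $\nu_\cO$ by $|t|^{\dim\cO-\dim[e,\fg]}$. Take $y=0$ and integrate over $Y'$. By \eqref{slice},
$$
\epsilon^{\dim\fg^f}m_\cO(\cB_n)\ll\epsilon^{\dim\fg}\,\nu_\cO(\mu^{-1}(\varpi^{2n-r}\Delta^\perp)).
$$
By homogeneity this says that
\begin{equation}\label{volume}
q^{n\dim\cO}m_\cO(\cB_n)\ll\nu_\cO(\mu^{-1}(\varpi^{-r}\Delta^\perp)).
\end{equation}

Now we use the hypothesis. The set $\WF(\pi)\cap\cS$ is closed and $\rho$-stable. With $f$ removed, it is compact modulo $\rho(\varpi^{\mathbb Z})$, and $\mu$ does not vanish on it. Hence $\mu$ is proper on $\WF(\pi)\cap\cS$. So the right side of \eqref{volume} is finite whenever $c_\cO\neq0$. By \eqref{bound}, $\cD(\pi)^{H_r}$ has finite dimension.

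\subsection{Proof of Part (3)}
Suppose that $\cD(r,y)\neq0$. By \eqref{bound}, $\cB_n$ meets $\WF(\pi)$ for large $n$. By \eqref{slice} and Lemma \ref{finite}, the coset $y+\varpi^{-r}\Delta^\perp$ then contains a nilpotent element.

We conclude by an argument that goes back to Howe. The nilpotent elements of $\Delta^\perp$ form a compact set, and each of them has a conjugate in $\varpi\Delta^\perp$. So a finite set $\Gamma\subset H^0(k)$ suffices to conjugate all of them into $\varpi\Delta^\perp$. Choose $b\geq1$ with $\varpi^{b-1}\Delta\subset\Ad(g)\Delta$ for all $g\in\Gamma$.

Let $\sigma$ be a subquotient of $\cD(\pi)$ with $\sigma^{H_{r+b}}\neq0$, where $r$ is large. The group $H_r/H_{r+b}$ is abelian, so $\sigma$ contains an eigenvector of $H_r$. Its character is $\psi_y$ with $y\in\varpi^{-r-b}\Delta^\perp$, and we may take $y$ nilpotent. Choose $g\in\Gamma$ with $\Ad(g)y\in\varpi^{1-r-b}\Delta^\perp$. The translate of the eigenvector by $g$ is then fixed by $H_{r+b-1}$.

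By induction there is an $r_0$ such that every nonzero subquotient has a nonzero $H_{r_0}$-fixed vector. The length of $\cD(\pi)$ is therefore at most $\dim\cD(\pi)^{H_{r_0}}$.

\subsection{Proof of Part (4)}
By Parts (1) and (2), $\cD(\pi)$ is a direct sum of irreducible unitary representations with finite multiplicities. Let $\lambda$ be non-central in $H^0$.

We claim that $\fr^f\neq\fr_H$. Otherwise $\lambda$ acts trivially on the self-dual $H$-module $\fg^f/\fh$, and hence on the sum of the non-trivial $\mathfrak{sl}_2$-submodules of $\fg$. This sum is $\fh$-stable, so the subalgebra it generates is an ideal. That ideal contains $f$, and hence contains $[\fg,\fg]$. So $\lambda$ is central, a contradiction.

Thus $\kappa_\lambda(\lambda(\varpi))<1$. Since $\pi$ is tempered, the eigenvalues of $\lambda(\varpi)$ on $r_\lambda\pi$ have absolute value $\leq1$. By Part (2), those on $r_\lambda(\cD(\pi))$ have absolute value $<1$. This is Casselman's criterion for square-integrability, which also holds for covers (\cite{BJ13}). This completes the proof of Theorem \ref{main2}.

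\section{Proof of Theorem \ref{main3}}

Consider the variety
$$
\wt\cS=\{(P,x)\in T^*(G/P_0):\ x\in\fn_P\cap\cS\}.
$$
Since $\cS$ is transversal to the adjoint orbits, $\wt\cS$ is a smooth symplectic subvariety of $T^*(G/P_0)$ (compare \cite{Gi09}). Its fiber over $f$ is $\cF$. The group $H$ acts on it with moment map $(P,x)\mapsto\mu(x)$, which we again denote by $\mu$. The group $\Gm$ acts by $(P,x)\mapsto(h(t)Ph(t)^{-1},\rho(t)x)$. This action commutes with $H$, and both $\mu$ and the symplectic form have weight $2$.

The proof has two steps. We first describe $\wt\cS$ over $\ol k$, and then read off the exponents from its tangent spaces.

\subsection{Step (1): the components of $\wt\cS$}
Let $\Sigma$ be a connected component of $\wt\cS$. The map $G\times\Sigma\rightarrow T^*(G/P_0)$ is smooth, so $\Sigma$ meets the open set where $T^*(G/P_0)\rightarrow\Omega$ is finite. By Lemma \ref{finite}, $\mu$ is generically finite on $\Sigma$ and takes nilpotent values. In particular $H^0$ has a dense orbit in $\Sigma$.

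Limits as $t\rightarrow0$ exist in $\Sigma$ and lie in $\cF$. By the theorem of Bia{\l}ynicki-Birula, there is a component $\cF_0$ of the $\Gm$-fixed locus whose attracting set $\Sigma^0$ is open. Let $P\in\cF_0$ and $Q=H^0\cap P$. The tangent weights at $P$ are non-negative, and the symplectic form pairs weight $a$ with weight $2-a$. So they belong to $\{0,1,2\}$. Let $W$ and $W_2$ be the spaces of weights $1$ and $2$. The fiber $E$ of $\Sigma^0$ over $P$ is $\Gm$-equivariantly isomorphic to $W\oplus W_2$.

The map $\mu$ has weight $2$, so it is linear on $W_2\subset E$. There it equals its differential at $P$, whose image is $\fq^\perp\subset\fh$. Hence $\fq^\perp$ consists of nilpotent elements. It is therefore isotropic, and so is an ideal of $\fq$ consisting of nilpotent elements. By the theorem of Borel and Tits there is a parabolic subalgebra $\fp\supset\fq$ of $\fh$ whose nilradical contains $\fq^\perp$. Taking orthogonal complements gives $\fp=\fq$.

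So $Q$ is parabolic. Since $H^0$ has a dense orbit in $\cF_0$, we get $\cF_0=H^0/Q$ and $W_2\cong\fn_Q$.

Choose the isomorphism $E\cong W\oplus\fn_Q$ equivariant also for a Levi subgroup $M_Q$. Then $\mu(w,n)=\mu_2(w)+n$, with $\mu_2$ quadratic. All these elements are isotropic, so $\mu_2(w)\in\fn_Q^\perp=\fq$. The $\fm_Q$-component of $\mu_2$ is the Hessian of a moment map at a fixed point. It is therefore the moment map $\mu_W$ of the symplectic representation $W$ of $M_Q$. After a change of the coordinate $n$,
\begin{equation}\label{model}
\mu(w,n)=\mu_W(w)+n .
\end{equation}
Thus $\mu_W$ takes nilpotent values. It is generically finite, because $\Sigma^0=H^0\cdot E$.

Such representations are known (compare \cite{K07}), and the argument is short. Generic finiteness excludes trivial summands. Let $u\in W$ be a highest weight vector of weight $\nu\neq0$, and let $u'$ be a vector of weight $-\nu$ that pairs non-trivially with $u$. Then $\mu_W(u+u')$ is the sum of $\mu_W(u)$, $\mu_W(u')$ and a nonzero element of the Cartan subalgebra. The first two terms have weights $2\nu$ and $-2\nu$. Since the sum is nilpotent, $\mu_W(u)\neq0$.

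Hence $2\nu$ is a root. This forces $\nu$ to be the highest weight of the standard representation of a symplectic factor, possibly $\SL_2$. That representation occurs only once, since a quadratic form in two variables has a non-trivial zero. So $W$ has the form stated in the theorem. If $f$ is even, then $-1\in\Gm$ acts trivially on $\wt\cS$, and $W=0$.

It follows that $\mu_W$ is finite. By \eqref{model}, $\mu$ is proper on $\Sigma^0=H^0\times_QE$. So the open subset $\Sigma^0$ is also closed, and $\Sigma=\Sigma^0$. Finally $\cF\cap\Sigma\subset\mu^{-1}(0)=\cF_0$. This proves Part (1). For even $f$ it also shows that
\begin{equation}\label{cotangent}
\Sigma\cong T^*(H^0/Q),
\end{equation}
compatibly with the moment maps.

\subsection{Step (2): the exponents}
By the geometric lemma, $r_\lambda(\Ind_{P_0}^G\chi)$ has a filtration with quotients
$$
\Ind_{L\cap P}^L\big(\chi_P\,|\fr\cap\fm_P|^{-1/2}\big).
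$$
Here $P$ runs over the $k$-rational conjugates of $P_0$ that contain $A$, modulo $L(k)$.

The set $\WF$ of such a quotient is contained in $\Ad(L(k))(\fl\cap\fn_P)$ (\cite[II.1]{MW87}). So its descent vanishes unless $P$ can be chosen in $\cF(k)$. The functor $\cD^L$ is exact. By Theorem \ref{main2}(2), every exponent of $A$ therefore has the form
\begin{equation}\label{raw}
\gamma^{-1}\cdot\chi_P\cdot|\fr\cap\fm_P|^{-1/2}\cdot|\fr^f/\fr_H|^{1/2},\qquad A\subset P\in\cF(k).
\end{equation}

We compute the tangent space of $\wt\cS$ at $(P,f)$ in two ways, as a virtual $A$-module. The tangent space of $T^*(G/P_0)$ is $\fg-\fm_P$, and the normal space of $\cS$ is $\fg-\fg^e=\fg-\fg^f$. On the other hand, Step (1) gives $\fh/\fq+W+\fn_Q$. Hence
$$
\fg^f-\fm_P=\fh-\fm_Q+W .
$$
Taking the parts of positive $\lambda$-weight turns \eqref{raw} into \eqref{exponent}. This completes the proof of Theorem \ref{main3}.

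\section{Proof of Theorem \ref{main4}}

We use the tables of \cite[Chapter 13]{C85} for dimensions, centralizers, closure relations and duality of nilpotent orbits.

Let $M_0$ be a Levi subgroup of type $A_2+3A_1$ in Case I, and of type $2A_2$ in Case II. Its Richardson orbit $\cO$ is the dual of $\cO^\vee$. It is the orbit $A_6$ or $D_5+A_1$ of regular nilpotent elements of $\fm$, and has dimension $114$. Its closure $\Omega$ contains the orbit of $f$, which has dimension $102$. Each $z_v$ is conjugate in $C$ into $Z(M_0^\vee)$. Hence $\WO(\pi)\subset\Omega$, as in Section 2.3.

Let $L$ be the Levi subgroup of type $(A_5)''$ in which $f$ is regular. Its connected center $A$ is a maximal torus of $H$. The proof has three steps.

\subsection{Step (1): first occurrence and cuspidality}
The element $f$ is regular in the second factor of $G_2\times\Sp_6\subset E_7$, under which $\fg=(14,1)+(1,21)+(7,14)$. Let $V_i$ be the $\mathfrak{sl}_2$-module of dimension $i+1$. Then
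\begin{equation}\label{e7}
\fg=\fh+V_2+V_6+V_{10}+7\otimes(V_4+V_8).
\end{equation}

Let $z$ satisfy \eqref{test}, with $f+z$ nilpotent. The $A$-weights of its components $z_i$ are proportional to $i+2$, and are not zero. By \eqref{e7}, $z$ is a weight vector for a short root, with $i=4$ or $i=8$.

So $f+z$ lies in a Levi subalgebra of type $D_6$, whose standard representation is $V_5\otimes\ol F^2$. There $z$ is $e^2\otimes X$ or $e^4\otimes X$, with $X$ nilpotent and nonzero. The partition of $f+z$ is $[9,3]$ or $[11,1]$. The corresponding orbits $D_6(a_1)$ and $D_6$ of $E_7$ have dimensions $114$ and $118$, so they do not lie in $\Omega$. Thus $f$ is a geometric first occurrence for $\Omega$.

The centralizer in $G$ of a non-trivial cocharacter of $A$ has type $A_5$, $A_5+A_1$ or $D_6$. It contains no conjugate of $M$, so the corresponding constant term of $\pi$ vanishes. By Theorem \ref{main1}(2), $\cD(\pi)$ is cuspidal. Its elements have uniform moderate growth, so they are rapidly decreasing (\cite[I.2]{MW95}). Its $L^2$-closure is therefore a direct sum of irreducible cuspidal representations.

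\subsection{Step (2): the Satake parameters}
Each component of $\wt\cS$ has dimension $12$. By \eqref{cotangent} it is the cotangent bundle of the full flag variety of $G_2$. It therefore contains $12$ points of $\cF$ fixed by $A$. We show that $\cF$ has at most $12$ such points, and we determine $\ell_P$.

Let $P\in\cF$ contain $A$. Since $f$ is regular in $\fl$, the group $L\cap P$ is the unique Borel subgroup of $L$ whose Lie algebra contains $f$. So $P$ is determined by a double coset in $W_L\bs W_G/W_{M_0}$. Equivalently, it is determined by an embedding of the maximal torus $T_C=Z(M_0^\vee)^0$ of $C$ into $T^\vee$, up to $W_L$. No root of $L^\vee$ is trivial on $T_C$.

The derived group $\SL_6$ of $L^\vee$ commutes with a subgroup $\SL_3$ of $G^\vee$, and
$$
56=(6,3)+(6^*,3^*)+(20,1).
$$
Let $p_1,\ldots,p_6$ and $a_1,a_2,a_3$ be the weights of $T_C$ on the standard representations of $\SL_6$ and $\SL_3$. They determine the embedding, and each family has sum zero. The $p_i$ are distinct. The sums $p_i+a_j$, and the sums of three distinct $p_i$, are weights of $56$. As quadratic forms,
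\begin{equation}\label{trace}
\sum p_i^2+\sum a_j^2=\frac1{12}\sum_{\nu}\nu^2,
\end{equation}
where $\nu$ runs over the weights of $56$.

Let $\Xi$ be the root system of the factor $G_2$ of $C$, with short roots of length $1$. In its root lattice, a squared distance is $0$, $1$ or at least $3$. Five distinct points have at most $7$ unit distances, and six have at most $9$. For $m$ points with sum zero, the sum of the squared lengths is $1/m$ times the sum of the squared distances. For three points with differences in the lattice it is $0$, $2/3$, $1$ or at least $5/3$. The value $1$ occurs exactly for a unit triangle.

We claim that the $a_j$ form a unit triangle in the plane of $\Xi$.

\textbf{Case I.} Here $56=4\cdot7+2\cdot14$ under $G_2$. In orthonormal coordinates $(x,y)$ on the plane, \eqref{trace} says that over the nine points
$$
\sum x^2=\sum y^2=3,\qquad\sum xy=0 .
$$
Since $\sum|p_i|^2\geq(9+6\cdot3)/6$, we have $\sum|a_j|^2\leq3/2$. We must exclude the values $0$ and $2/3$.

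If the value is $0$, the $p_i$ are distinct elements of $\Xi\cup\{0\}$ with $\sum|p_i|^2=6$. So they are the six short roots. But three consecutive short roots add up to twice a short root, which is not a weight.

If the value is $2/3$, the $a_j$ are $u/3$, $u/3$ and $-2u/3$ for a short root $u$, say $u=(1,0)$. The points $p_i+u/3$ and $p_i-2u/3$ all lie in $\Xi\cup\{0\}$. So $p_i+u/3$ is $(0,0)$, $(1,0)$, or $(x,\pm\sqrt3/2)$ with $x\in\{-\frac12,\frac12,\frac32\}$. The conditions $\sum y=0$ and $\sum y^2=3$ put two points in each of the three rows. The condition $\sum xy=0$ gives the two outer rows the same sum $s$ of abscissae, and $s$ is an integer. But the six abscissae add up to $2$, so $1+2s=2$. This is impossible.

\textbf{Case II.} Write weights as $p=(p',p'')$, according to $C=G_2\times\SL_2$. Here $56=3\cdot(7,2)+5\cdot(1,2)+(1,4)$, and \eqref{trace} gives
$$
\sum|p_i'|^2+\sum|a_j'|^2=3,\qquad\sum(p_i'')^2+\sum(a_j'')^2=6 .
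$$
All $p_i''+a_j''$ are odd. If some $a_j''$ is nonzero, then $\sum(a_j'')^2=8/3$ and $\sum(p_i'')^2=10/3$. This forces five of the $p_i''$ to be equal. The five corresponding $p_i'$ are distinct, so $\sum|p_i'|^2\geq(7+3\cdot3)/5>3$, a contradiction.

Hence all $a_j''$ vanish, and $p_i''=\pm1$, with each sign taken three times. The only weights with second coordinate $\pm3$ are $(0,\pm3)$. So the $p_i'$ form two triples of distinct points, each with sum zero. If all $a_j'$ vanish, these are lattice points, and each triple contributes at least $2$ to $\sum|p_i'|^2$. This is too much. So $\sum|p_i'|^2\leq7/3$, each triple contributes $1$, and $\sum|a_j'|^2=1$.

This proves the claim. In both cases the set of weights of $56$ contains exactly six translates of a given unit triangle. So the $a_j$ determine the $p_i$ up to order. There are $12$ ordered unit triangles with sum zero. Therefore $\cF$ has at most $12$ points fixed by $A$, and $\wt\cS$ is connected.

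The differences $a_i-a_j$ are the pullbacks under $\ell_P$ of the short roots of $H^\vee$. We have shown that they are the short roots of the factor $G_2$ of $C$. So $\ell_P$ is the projection to that factor, up to the Weyl group. It is trivial on the center of $G^\vee$, since $G_2(F_v)$ has no non-trivial characters. Now \eqref{satake}, with $h_Q^\vee=0$, gives the assertion on Satake parameters.

\subsection{Step (3): non-vanishing and genericity}
Let $y\in\fh(F)$ be regular nilpotent, with neutral element $Z$. By Step (2), $\mu:\wt\cS\rightarrow\fh$ is the Springer resolution. So there is exactly one $x\in\Omega\cap\cS$ with $\mu(x)=y$, and it is $F$-rational. Its $H$-orbit is dense in $\Omega\cap\cS$, so $x\in\cO$.

By Lemma \ref{finite}, $x$ has weight $-2$ for $h+Z$. Write $h+Z=h_x+Z'$, where $h_x$ is neutral for $x$ and $Z'$ is a split semisimple element centralizing $x$. The element $h+Z$ is neutral for $f+y$. By \eqref{e7}, the centralizer of $f+y$ has dimension $2+3+5+7=17$, so its orbit has dimension $116$. Hence $h+Z$ is not neutral for $x$, and $Z'\neq0$.

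Thus $x$ lies in a proper Levi subalgebra of a parabolic $F$-subgroup. Since $M$ is maximal, $x$ is $G(F)$-conjugate to a regular nilpotent element of $\fm$. These elements form a single $M(F)$-orbit, because $G$ is adjoint.

The constant term of $\pi$ for $M$ has a nonzero Whittaker coefficient. Apply Lemma \ref{quasi}, taking for $S$ a neutral element in $\fm$ plus a large element of the center of $\fm$. It gives $x\in\WO(\pi)$, and $x$ is maximal since $\WO(\pi)\subset\Omega$. By Theorem \ref{main1}(4), $y\in\WO(\cD(\pi))$. So $\cD(\pi)$ is nonzero and generic. This completes the proof of Theorem \ref{main4}.

\end{document}
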